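\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
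\DeclareMathOperator{\Tot}{Tot}

\title[A moving lemma on regular schemes]{A moving lemma for \'etale cohomology with support on regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that \'etale cohomology classes with support can be moved into good position on every regular Noetherian scheme with an ample line bundle. The coefficients may be any finite local system of invertible order. For such coefficients, this extends Schreieder's moving lemma from smooth varieties with a smooth projective compactification to mixed characteristic, with no condition on ramification or reduction. We deduce effacement, injectivity and purity theorems along closed subsets of arbitrary dimension. An example shows that, in this generality, the new support has to depend on the class and the statement fails for $\Z_\ell$-coefficients.
\end{abstract}

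\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Chow's moving lemma \cite{Chow} and the effacement theorem of Bloch--Ogus and Gabber \cite{BO,CTHK} both replace the support of a class by one in better position. Schreieder \cite[Theorem 1.1]{Sch} found a statement that links the two. Let $X$ be a smooth variety over a field which has a smooth projective compactification, and let $S,Z\subset X$ be closed with $Z$ nowhere dense. He proved that cohomology classes supported on $Z$ can be moved, inside a closed subset of dimension $\dim Z+1$, to classes whose support meets $S$ properly.

His proof moves the diagonal of the compactification, so it needs a ground field and smoothness. In mixed characteristic, the results on classes with support that we know from the literature are local: they concern the case where $S$ is finite. For smooth schemes over an excellent discrete valuation ring, effacement was proven by L\"uders \cite{Lu}, following Gillet--Levine \cite{GL}; see \cite[Section 1]{Lu} for the history. On the side of cycles, Gabber--Liu--Lorenzini \cite{GLL} have a moving lemma for horizontal $1$-cycles on arithmetic schemes.

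In this paper we prove the moving lemma for \'etale cohomology with finite invertible coefficients, for arbitrary $S$, on all regular Noetherian schemes with an ample line bundle.

\subsection{Main result}
The codimension of a subset of a Noetherian scheme $S$ is the infimum of $\dim\OO_{S,s}$ over its points $s$.

\begin{theorem}[Moving lemma]\label{thm:main}
Let $X$ be a regular Noetherian scheme with an ample line bundle, and let $F$ be a finite locally constant abelian \'etale sheaf whose order is invertible on $X$. Let $Z\subset X$ be closed of codimension at least $c\geq1$, and let $f\colon S\to X$ be of finite type. Given finitely many classes $\alpha_j\in H^\ast_Z(X,F)$, there are closed subsets $Z'\subset W\subset X$ with $Z\subset W$ such that:
\begin{enumerate}
\item $Z'$ and $W$ have codimension at least $c$ and $c-1$ in $X$, respectively;
\item $f^{-1}(Z')$ and $f^{-1}(W\setminus Z)$ have codimension at least $c$ and $c-1$ in $S$, respectively;
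\item the image of each $\alpha_j$ in $H^\ast_W(X,F)$ comes from $H^\ast_{Z'}(X,F)$.
\end{enumerate}
\end{theorem}

To get proper intersection with a closed subset, take for $S$ the disjoint union of its components. The scheme $X$ need not be excellent or of finite type over any base, and $F$ need not come from a base. For example, let $X$ be any regular flat quasi-projective scheme over $\Z_p$ and let $S$ be its special fibre. Then classes supported on $S$ are moved to supports that meet $S$ properly.

The theorem of \cite{Sch} covers further cohomology theories, and there $Z'$ and $W$ work for all classes at once. The latter remains true for the usual arithmetic schemes, because their cohomology groups are finite.

\begin{corollary}\label{cor:uniform}
In Theorem \ref{thm:main}, assume that $X$ is quasi-projective over $\Z$ or over $\Z_p$, and fix $i$. Then $Z'$ and $W$ can be chosen such that $H^i_Z(X,F)\to H^i_W(X\setminus Z',F)$ is zero.
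\end{corollary}

We now describe what replaces the diagonal. By Artin's theorem on \v Cech cohomology, a class $\alpha\in H^i_Z(X,F)$ is determined by a finite Galois group and its inertia subgroups. It therefore extends to a quotient of a product of projective spaces over $X$, away from the points where the stabilizer is too large. We pass to a Sylow subgroup and resolve the quotient. This yields a scheme $V$ that is \emph{smooth and projective over $X$}, and a class on an open subset of $V$ that restricts to $\alpha$ on a regular alteration $T\subset V$ of $X$. The main point is that this class is supported in codimension $c$ in every fibre of $V\to X$. This comes from the fact that, on the normalization in a separable closure, the fixed locus of any group of Galois automorphisms is irreducible or empty. We then move $T$ inside $V$.

Several ideas are borrowed. Moving a class by moving a correspondence, and the treatment of the boundary in Proposition \ref{prop:presentation}, are from \cite{Sch}. Lowering the excess by residual intersections goes back to \cite{Chow}. Bogomolov--Tschinkel \cite{BT} used quotients by finite $\ell$-groups as universal spaces for unramified classes, and the passage to a Sylow subgroup is Gabber's \cite{ILO}. The limit argument in Lemma \ref{lem:limit} is Panin's \cite{Pa}.

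\subsection{Effacement and purity along closed subsets}
Let $X$ and $F$ be as in Theorem \ref{thm:main}, and let $S\subset X$ be closed. As in \cite{Sch}, we write $X_S$ for the system of open neighbourhoods of $S$, and $F_j^SX$ for the system of those whose complement has codimension greater than $j$. We put $F_jX:=F_j^\emptyset X$. The cohomology of such a system is the direct limit. The next two results extend \cite[Corollaries 1.2, 1.3 and 1.6]{Sch}.

\begin{corollary}[Global effacement]\label{cor:effacement}
Let $Z\subset X$ be closed of codimension at least $c\geq 1$, and assume $\dim S<c$. Every class in $H^\ast_Z(X_S,F)$ dies in $H^\ast_W(X_S,F)$ for some closed $W\supset Z$ of codimension at least $c-1$. In particular, there are exact sequences
$$
0\lra H^i(X_S,F)\lra H^i(X_S\setminus Z,F)\lra H^{i+1}_Z(X_S,F)\lra0 .
$$
\end{corollary}

\begin{corollary}[Injectivity and purity]\label{cor:purity}
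Let $j\geq0$.
\begin{enumerate}
\item If $\dim S\leq j$, then $H^\ast(F_j^SX,F)\to H^\ast(F_jX,F)$ is injective.
\item If $\dim S\leq j+1$, then $H^\ast(F^S_{j+1}X,F)$ and $H^\ast(F_{j+1}X,F)$ have the same image in $H^\ast(F_jX,F)$.
\end{enumerate}
\end{corollary}

The case $\dim S=0$ of Corollary \ref{cor:effacement} is the local statement behind the Gersten conjecture. We do not assume it; it is obtained in the same induction as the moving lemma.

\subsection{Sharpness}
For general $X$, one can neither treat all classes at once nor pass to $\ell$-adic coefficients, even if $Z=S$ is a closed point.

\begin{theorem}\label{thm:example}
Let $p\neq\ell$ be primes. There is a Dedekind domain $A\supset\Z_{(p)}$ with a closed point $z\in X=\Spec A$ such that:
\begin{enumerate}
\item the map $H^3_z(X,\Z/\ell(2))\to H^3(U,\Z/\ell(2))$ is non-zero for every open $U\ni z$;
\item some class in the continuous cohomology group $H^3_z(X,\Z_\ell(2))$ has non-zero image in $H^3(U,\Z_\ell(2))$ for every open $U\ni z$.
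\end{enumerate}
\end{theorem}

We do not know whether the moving lemma holds with $\Z_\ell$-coefficients when $X$ is of finite type over $\Z$. For algebraic K-theory, the recent preprint \cite{OA} gives a counterexample already to the local statement.

\section{Preliminaries}

\subsection{Conventions}
Up to the end of Section \ref{sec:moving}, we fix a prime $\ell$ and put $\Lambda=\Z/\ell^\nu$. Schemes are over $\Z[1/\ell]$, and they are Noetherian except for the infinite covers in Section \ref{subsec:artin}. An \emph{arithmetic scheme} is a quasi-projective $\Z[1/\ell]$-scheme; it need not be flat. A \emph{local system} is a finite locally constant \'etale sheaf of $\Lambda$-modules. Pullbacks of a local system are denoted by the same letter. For $U\subset X$ open, $H^i_Z(U,F)$ means $H^i_{Z\cap U}(U,F)$.

For $S\subset X$ closed and irreducible and $x\in S$, put $\codim_S(x)=\dim\OO_{S,x}$. If $\cS$ is a finite set of irreducible closed subsets and $B\subset X$ is any subset, put
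$$
\codim_{\cS}B:=\inf\{\codim_S(x)\mid S\in\cS,\ x\in B\cap S\}.
$$
If $p\colon V\to X$ is flat and $v\in p^{-1}(S)$, then
\begin{equation}\label{eq:flat}
\dim\OO_{p^{-1}(S),v}=\codim_S(p(v))+\dim\OO_{p^{-1}(p(v)),v}.
\end{equation}

We use absolute purity and the Gysin formalism; see \cite{Fu} and \cite[Exp.\ XVI]{ILO}. A closed immersion $T\subset V$ of regular schemes of pure codimension $n$ has a class $\cl(T)\in H^{2n}_T(V,\Lambda(n))$. It induces Gysin isomorphisms $H^i_Z(T,F)\simeq H^{i+2n}_Z(V,F(n))$ for $Z\subset T$ closed. These are transitive, and they commute with pullback to any regular scheme in which the preimage of $T$ is regular of codimension $n$. A smooth projective morphism $p\colon V\to X$ of pure relative dimension $n$ has trace maps $p_\ast\colon H^{i+2n}_Y(V,F(n))\to H^i_Z(X,F)$ for $p(Y)\subset Z$. They satisfy the projection formula and commute with Gysin maps and with any base change.

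\subsection{Alterations, joins and quotients}
An \emph{$\ell'$-alteration} is a projective, surjective, generically finite morphism of integral schemes whose degree is prime to $\ell$.

\begin{theorem}\label{thm:tools}\leavevmode
\begin{enumerate}
\item {\rm(de Jong, Gabber, Illusie, Temkin; \cite[Exp.\ X]{ILO}, \cite[Theorem 1.2.5]{Te})} Let $X$ be an integral arithmetic scheme and $Z\subsetneq X$ closed. There is an $\ell'$-alteration $\pi\colon T\to X$ such that $T$ is regular and $\pi^{-1}(Z)$ is the support of a strict normal crossing divisor.
\item {\rm(Artin; \cite{Ar}, \cite[III.2.17 and III.2.18]{Mi})} On a Noetherian scheme in which every finite set lies in an affine open subset, \v Cech cohomology computes \'etale cohomology. If $A_1,A_2$ are strict henselizations of a Noetherian ring $A$ at two primes, then every faithfully flat \'etale $A_1\otimes_AA_2$-algebra has a retraction.
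\item {\rm(Popescu; \cite{Po})} Every regular local ring is a filtered colimit of regular local rings that are essentially of finite type over $\Z$.
\end{enumerate}
\end{theorem}

We also need Gabber's modification theorem, in the following form.

\begin{theorem}\label{thm:gabber}
Let $X$ be a regular integral arithmetic scheme, and let $P$ be an integral smooth projective $X$-scheme. Let $G$ be a finite $\ell$-group that acts generically freely on $P$ over $X$. Then there are projective birational morphisms $P'\to P$ and $V\to P'/G$ of integral schemes, the first of them equivariant, with the following properties.
\begin{enumerate}
\item $V$ is smooth over $X$ and carries a relative normal crossing divisor. Let $V_s$ be the set of points that lie on exactly $s$ of its branches.
\item The conjugacy class of the stabilizer of a geometric point of $P'$ above the image of $v\in V$ is locally constant on each $V_s$, and it is trivial on $V_0$.
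\end{enumerate}
\end{theorem}

\begin{proof}
Give $P$ and $X$ the trivial log structures. The action is tame because $\ell$ is invertible. By \cite[Exp.\ X, Theorem 1.1]{ILO}, there is an equivariant projective modification $P'$ which is log regular, with the preimage of the non-free locus as boundary, such that the action on $P'$ is very tame and $P'/G$ is log smooth over $X$. For a very tame action, the stabilizer of a point acts trivially on the log stratum through that point, and $P'\to P'/G$ is Kummer \'etale \cite[Exp.\ VI, 3.1 and Th\'eor\`eme 3.2]{ILO}. So the stabilizer is locally constant on the loci in $P'/G$ where the log structure has fixed rank.

Let $V\to P'/G$ be a resolution by a log blow-up; see \cite{Ni} or \cite[Exp.\ VIII, Theorem 3.4.9]{ILO}. Then $V$ is log smooth over $X$ and its characteristic monoids are free, which gives (1). A morphism of log schemes induces maps of characteristic monoids with trivial kernel. Hence the rank of the log structure of $P'/G$ is locally constant along each $V_s$, which gives (2).
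\end{proof}

\subsection{Coniveau}
Let $N^cH^i_Z(X,F)$ be the group of classes that come from $H^i_{Z_1}(X,F)$ for some closed $Z_1\subset Z$ of codimension at least $c$ in $X$. The next lemma uses deformation to the normal cone, as in \cite{Ro}.

\begin{lemma}\label{lem:pullback}
If $f\colon X'\to X$ is a morphism of regular arithmetic schemes, then $f^\ast$ maps $N^cH^i_Z(X,F)$ into $N^cH^i_{f^{-1}(Z)}(X',F)$.
\end{lemma}

\begin{proof}
This is clear for flat $f$. So we may assume that $f$ is a closed immersion and that $\codim Z\geq c$.

Suppose first that $X'$ is a divisor with equation $t$. For any class $\alpha$ with support, the Gysin image of $f^\ast\alpha$ is, up to sign, the residue of $(t)\cup\alpha|_{X\setminus X'}$, where $(t)$ is the Kummer class. If $\alpha|_{X\setminus X'}$ comes from a closed subset $Z_1\subset X\setminus X'$ of codimension at least $c$, this residue comes from $\bar Z_1\cap X'$, which has codimension at least $c$ in $X'$. Thus
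\begin{equation}\label{eq:specialization}
\alpha|_{X\setminus X'}\in N^c\quad\Longrightarrow\quad f^\ast\alpha\in N^c.
\end{equation}
If $X'$ is any regular divisor, then $Z\cap X'$ has codimension at least $c-1$ in $X'$. By \eqref{eq:specialization}, $f^\ast\alpha$ vanishes near each of its points of codimension $c-1$, and so lies in $N^c$.

In general, consider the deformation of $X$ to the normal bundle $\mathcal N$ of $X'$. Its total space is regular and contains $\mathcal N$ as a principal divisor with complement $X\times\mathbb G_m$. By \eqref{eq:specialization}, the pullback of $f^\ast\alpha$ to $\mathcal N$ lies in $N^c$. Over the flag bundle of $\mathcal N$, the zero section is a composition of inclusions of regular divisors. Hence the pullback of $f^\ast\alpha$ to the flag bundle lies in $N^c$. It remains to descend along a $\PP^r$-bundle $q$. We have $a=q_\ast(h^r\cup q^\ast a)$ with $h=c_1(\OO(1))$. Cup product with $h$ maps $N^s$ into $N^{s+1}$, because a line bundle is trivial near each generic point of a support. As $q_\ast$ maps $N^{c+r}$ into $N^c$, the lemma follows.
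\end{proof}

Let $T$ be a scheme, $D\subset T$ closed, and $F\to I$ an injective resolution. We write $\cK_D$ for the complex of flasque Zariski sheaves $U\mapsto\Gamma_D(U,I)$, so that $H^i(T,\cK_D)=H^i_D(T,F)$. Let $N^s\cK_D$ be the subcomplex of sections whose support has codimension at least $s$ in $T$. The rows of the $E_1$-page of this filtration are the Cousin complexes
$$
\cC^\bullet_q(D),\qquad \cC^s_q(D)=\bigoplus_{x\in D,\ \dim\OO_{T,x}=s}x_\ast H^{s+q}_x(T,F);
$$
see \cite[Section 1]{CTHK}. If $\codim D\geq s_0$, the following are equivalent at any point of $T$:
\begin{itemize}
\item[(a)] $N^{s+1}\cK_D\to N^s\cK_D$ is zero on the stalks of all cohomology sheaves for $s\geq s_0$;
\item[(b)] the stalks of all $\cC^\bullet_q(D)$ are exact in degrees greater than $s_0$.
\end{itemize}
Indeed, (a) gives short exact sequences that splice to (b). For the converse, use descending induction on $s$. The cohomology of $N^{s+1}$ then injects into the cycles of $\cC^{s+1}$. By (b), it consists of residues of elements of $\cC^s$, and these die in $N^s$.

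We call a regular scheme $T$ \emph{effaceable} if (a) holds everywhere for $D=T$, $s_0=0$ and all local systems on open subsets. Then $\cC^\bullet_q(T)$ is a flasque resolution of $\cH^q:=\cH^q(\cK_T)$.

\begin{lemma}\label{lem:leray}
Let $D=\bigcup D_j$ be a strict normal crossing divisor on a regular scheme $T$. Assume that the intersections $D_J=\bigcap_{j\in J}D_j$ with $J\neq\emptyset$ are effaceable. Then for $c\geq1$, every class in $N^cH^i_D(T,F)$ comes from $H^i(T,\tau_{\leq i-c+1}\cK_D)$.
\end{lemma}

\begin{proof}
By purity, $\cC^\bullet_q(D_J)$ is exact except in degree $|J|$. The sequence of complexes
$$
\cdots\lra\bigoplus_{|J|=2}\cC^\bullet_q(D_J)\lra\bigoplus_{|J|=1}\cC^\bullet_q(D_J)\lra\cC^\bullet_q(D)\lra0
$$
is exact, since the summands of a point $x$ form the augmented chain complex of a simplex. Hence $\cC^\bullet_q(D)$ is exact except in degree $1$. So each of the $c-1$ maps $N^c\cK_D\to\dots\to N^1\cK_D=\cK_D$ is zero on cohomology sheaves. Such a map is zero on the $E_2$-page, and hence on the $E_\infty$-page, of the hypercohomology spectral sequence. It therefore raises the filtration of the abutment by one. Step $c-1$ of the filtration on $H^i(T,\cK_D)$ is the image of $H^i(T,\tau_{\leq i-c+1}\cK_D)$.
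\end{proof}

\section{Moving correspondences}\label{sec:correspondences}

In this section, schemes have an ample line bundle but need not be regular.

\begin{definition}
A class $\alpha\in H^i_Z(X,F)$ is \emph{$c$-movable relative to $\cS$} if there are closed subsets $Z'\subset W\subset X$ with $Z\subset W$ and
$$
\codim_{\cS}Z'\geq c,\qquad\codim_{\cS}(W\setminus Z)\geq c-1,
$$
such that the image of $\alpha$ in $H^i_W(X,F)$ comes from $H^i_{Z'}(X,F)$. Equivalently, $\alpha$ dies in $H^i_W(X\setminus Z',F)$. We say that $\alpha$ is \emph{$c$-movable} if this holds for all $\cS$.
\end{definition}

\begin{definition}
A \emph{regular class of codimension $n\geq1$} on $V$ is a pair $(T,\theta)=(\psi^{-1}(T_0),\psi^\ast\cl(T_0))$, where $T_0\subset V_0$ is a closed immersion of regular arithmetic schemes of pure codimension $n$ and $\psi\colon V\to V_0$ is any morphism.
\end{definition}

Regular classes are stable under pullback. A section $s$ of a line bundle has a localized Chern class $\cl(s)\in H^2_{\{s=0\}}(V,\Lambda(1))$. If the line bundle is globally generated, then $(T\cap\{s=0\},\theta\cup\cl(s))$ is regular of codimension $n+1$. To see this, note that $\cl(s)$ is pulled back from the class of the zero section of $\OO_{\PP^a}(1)$, and replace $V_0$ by its product with the total space of this bundle.

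We recall a standard avoidance fact. If $L$ is ample and $x_1,\dots,x_k$ are points, then for all $m\gg0$ some section of $L^m$ vanishes at none of them. Indeed, number the points such that $x_j$ is not in the closure of $\{x_1,\dots,x_{j-1}\}$. For $m\gg0$ there are sections $s_j$ that vanish at $x_1,\dots,x_{j-1}$ but not at $x_j$. Now add $s_j$ or not, successively for $j=1,\dots,k$.

\begin{proposition}\label{prop:linkage}
Every regular class $(T,\theta)$ of codimension $n$ is $n$-movable.
\end{proposition}

\begin{proof}
We show by induction on $e\geq0$, for all $V$ and $n$ simultaneously, that $\theta$ is $n$-movable relative to $\cS$ if $\codim_{\cS}T\geq n-e$. For $e=0$, take $Z'=W=T$. Let $e\geq1$.

\smallskip\noindent\textbf{Step 1.} The blow-up.

Choose a line bundle $L_0$ on $V_0$ such that $\mathcal I_{T_0}\otimes L_0$ is generated by $r+1\geq2$ sections. They embed the blow-up of $V_0$ along $T_0$ into $\PP^r_{V_0}$ as a regular subscheme of codimension $r$. Its exceptional divisor $E_0$ is a bundle of linear subspaces $\PP^{n-1}\subset\PP^r$ over $T_0$, and $\OO(1)$ restricts to $L_0(-E_0)$. Pulling back the classes of the blow-up and of $E_0$, we get regular classes $(\tilde V,\tilde\theta)$ and $(E,\epsilon)$ on $P:=\PP^r_V$, of codimensions $r$ and $r+1$.

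Let $q\colon P\to V$ be the projection, $h=c_1(\OO(1))$ and $\lambda=c_1(\psi^\ast L_0)$. The relations
\begin{equation}\label{eq:blowup}
\epsilon=(\lambda-h)\cup\tilde\theta\ \text{ with support in }\tilde V,\qquad q_\ast(h^{n-1}\cup\epsilon)=\theta\ \text{ with support in }T
\end{equation}
hold over $V_0$, hence over $V$. Likewise $q_\ast(h^j\cup\epsilon)=0$ for $j<n-1$. So \eqref{eq:blowup} remains true if we twist $\OO(1)$ and $\psi^\ast L_0$ by the same line bundle from $V$. We may thus assume that $h=c_1(H)$ and $\lambda=c_1(L)$, where $H$ is ample on $P$ and $L$ is ample on $V$.

Let $\cS'=\{\PP^r_S\mid S\in\cS\}$. The fibres of $\tilde V\to V$ are points over $V\setminus T$ and have dimension $n-1$ over $T$. By \eqref{eq:flat},
\begin{equation}\label{eq:bounds}
\codim_{\cS'}(\tilde V\setminus E)\geq r,\qquad\codim_{\cS'}\tilde V\geq r-(e-1).
\end{equation}

\smallskip\noindent\textbf{Step 2.} The residual classes.

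Put $C_0=\tilde V$. For $j=1,\dots,n$, choose a large integer $m_j$ prime to $\ell$ and a section $s_j$ of $H^{m_j}$ that is non-zero at the generic points of all $C_{j-1}\cap\PP^r_S$. Put $C_j=C_{j-1}\cap\{s_j=0\}$ and $C=C_{n-1}$. Taking $m_n$ large enough, we also find a section $t$ of $L^{m_n}$ such that $q^\ast t$ is non-zero at the generic points of all $C\cap\PP^r_S$. With $\kappa=\cl(s_1)\cup\dots\cup\cl(s_{n-1})$, consider
$$
(T_1,\theta_1)=(C\cap\{q^\ast t=0\},\ \tilde\theta\cup\kappa\cup\cl(q^\ast t)),\qquad(T_2,\theta_2)=(C_n,\ \tilde\theta\cup\kappa\cup\cl(s_n)).
$$
These are regular classes of codimension $n+r$. Each cut raises both bounds in \eqref{eq:bounds} by one, so
$$
\codim_{\cS'}(C\setminus E)\geq n+r-1,\qquad\codim_{\cS'}T_k\geq n+r-(e-1)\quad(k=1,2).
$$
By the first relation in \eqref{eq:blowup}, $\theta_1-\theta_2=m_n\,\epsilon\cup\kappa$ with support in $C$. With support in $E$, we have $\epsilon\cup\kappa=m_1\cdots m_{n-1}\,h^{n-1}\cup\epsilon$. Hence
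\begin{equation}\label{eq:residual}
q_\ast\theta_1-q_\ast\theta_2=m_1\cdots m_n\,\theta\quad\text{with support in }T\cup q(C).
\end{equation}

\smallskip\noindent\textbf{Step 3.} Conclusion.

By induction, $\theta_k$ is $(n+r)$-movable relative to $\cS'$, say with subsets $Z'_k\subset W_k$. Put
$$
Z'=q(Z'_1\cup Z'_2),\qquad W=T\cup q(C\cup W_1\cup W_2).
$$
The set $W\setminus T$ is covered by the images of $C\setminus E$ and of the $W_k\setminus T_k$. By \eqref{eq:flat}, we get $\codim_{\cS}Z'\geq n$ and $\codim_{\cS}(W\setminus T)\geq n-1$. Since $m_1\cdots m_n\in\Lambda^\times$, the proposition follows from \eqref{eq:residual}.
\end{proof}

\begin{definition}\label{def:presentation}
A \emph{$c$-presentation} of $\alpha\in H^i_Z(X,F)$ consists of
\begin{enumerate}
\item a smooth projective morphism $p\colon V\to X$ of pure relative dimension $n$, and closed subsets $R\subset Y\subset V$ which have codimension at least $c+1$ and $c$, respectively, in every fibre of $p$;
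\item a class $\beta\in H^i_Y(V\setminus R,F)$;
\item a regular class $(T,\theta)$ of codimension $n$ on $V$ with $T\cap R=\emptyset$ and $p(T\cap Y)\subset Z$,
\end{enumerate}
such that $\alpha=p_\ast(\theta\cup\beta)$. Here $\theta\cup\beta$ is viewed, by excision, as a class on $V$ with support in $T\cap Y$.
\end{definition}

Presentations are stable under arbitrary base change $X'\to X$ and under enlarging $Z$.

\begin{proposition}\label{prop:presentation}
A class with a $c$-presentation is $c$-movable.
\end{proposition}

\begin{proof}
Given $\cS$, let $\cS'$ consist of the irreducible components of $Y\cap p^{-1}(S)$ and those of $R\cap p^{-1}(S)$, for $S\in\cS$. Proposition \ref{prop:linkage} gives closed subsets $T'\subset\mathcal W$ with $T\subset\mathcal W$ and a class $\theta'$ with support in $T'$, such that $\theta=\theta'$ with support in $\mathcal W$ and
$$
\codim_{\cS'}T'\geq n,\qquad\codim_{\cS'}(\mathcal W\setminus T)\geq n-1.
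$$
Put
$$
Z'=p(T'\cap Y)\cup p(\mathcal W\cap R),\qquad W=Z\cup p(\mathcal W\cap Y).
$$
Suppose that $v$ has codimension $a$ in a component of $Y\cap p^{-1}(S)$. Applying \eqref{eq:flat} to the generic point of that component and then to $v$, we get $\codim_S(p(v))\geq a+c-n$. For $R$ in place of $Y$, the bound is $a+c+1-n$. Since $T\cap R=\emptyset$ and $p(T\cap Y)\subset Z$, it follows that $\codim_{\cS}Z'\geq c$ and $\codim_{\cS}(W\setminus Z)\geq c-1$.

Over $U=X\setminus Z'$, the sets $\mathcal W$ and $R$ are disjoint. So $\eta\mapsto p_\ast(\eta\cup\beta)$ defines a map
$$
H^{2n}_{\mathcal W}(V,\Lambda(n))\lra H^i_W(U,F).
$$
It sends $\theta$ to the image of $\alpha$. It sends $\theta'$ to zero, because $T'\cap Y$ has no point over $U$.
\end{proof}

\section{Extending classes by means of inertia groups}\label{sec:inertia}

\subsection{Classes attached to families of subgroups}
Let $G$ be a finite group and $M$ a finite $\Lambda[G]$-module. A \emph{family} is a set of subgroups of $G$ that is stable under conjugation and under taking subgroups. The families are the open sets of a topology on the finite set of conjugacy classes of subgroups, and we view them as spaces in this way. The closure of the class of $H$ consists of the classes of the subgroups that contain $H$. For a family $\cG$, put
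$$
\Omega_{\cG}=\bigsqcup_{H\in\cG}G/H,\qquad C(\cG)=\Map_G(\Omega_{\cG}^{\bullet+1},M),
$$
with the \v Cech differential. Given families $\cE\subset\cF$, let $\cA=\cA(\cF,\cE)$ be the complex of sheaves on $\cF$ associated to the presheaf
$$
\cG\longmapsto\ker\big(C(\cG)\to C(\cG\cap\cE)\big).
$$
Note that $\cA$ vanishes on $\cE$.

Let a subgroup $G_1\subset G$ act on an arithmetic scheme $\tilde Q$, with quotient $q\colon\tilde Q\to Q$. We send a point of $Q$ to the conjugacy class in $G$ of the stabilizer of a geometric point above it. This map $\gamma$ is continuous, since fixed loci are closed. Put $Q_{\cG}=\gamma^{-1}(\cG)$. A finite $G$-set $\Omega$ defines the \'etale sheaf $\Omega_Q=(q_\ast\Omega)^{G_1}$, whose stalk at a point with stabilizer $H$ is $\Omega^H$. The functor $\Omega\mapsto\Omega_Q$ commutes with finite products, and $(\Omega_{\cG})_Q\to Q$ has image $Q_{\cG}$. Hence $\Lambda[(\Omega_{\cG})_Q^{\bullet+1}]$ resolves the extension by zero of $\Lambda$ from $Q_{\cG}$. For an injective resolution $M_Q\to I$, we get maps
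\begin{equation}\label{eq:zigzag}
C(\cG)\lra\Tot\Hom\big(\Lambda[(\Omega_{\cG})_Q^{\bullet+1}],I\big)\longleftarrow\Gamma(Q_{\cG},I),
\end{equation}
the second of which is a quasi-isomorphism. All three terms are presheaves in $\cG$ with surjective restriction maps. Taking the kernels of restriction to $\cG\cap\cE$, sheafifying and using adjunction, we obtain a morphism
\begin{equation}\label{eq:u}
\gamma^{-1}\cA\lra\cK_{Q_{\cF}\setminus Q_{\cE}}
\end{equation}
in the derived category of Zariski sheaves on $Q_{\cF}$. So each $\xi\in H^i(\cF,\cA)$ gives a class
$$
\xi_Q\in H^i_{Q_{\cF}\setminus Q_{\cE}}(Q_{\cF},M_Q).
$$

This construction is natural. Let $G_1\subset G_2\subset G$, let $\tilde Q_1\to\tilde Q_2$ be a $G_1$-equivariant map from a $G_1$-scheme to a $G_2$-scheme, and let $g\colon Q_1\to Q_2$ be the map of quotients. Then $g^{-1}((Q_2)_{\cG})\subset(Q_1)_{\cG}$, and the natural maps $g^{-1}\Omega_{Q_2}\to\Omega_{Q_1}$ are compatible with \eqref{eq:zigzag}. Therefore
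\begin{equation}\label{eq:natural}
g^\ast\xi_{Q_2}=\xi_{Q_1}\quad\text{on }g^{-1}((Q_2)_{\cF}),\text{ with support in }g^{-1}((Q_2)_{\cF}\setminus(Q_2)_{\cE}).
\end{equation}

\subsection{All classes arise in this way}\label{subsec:artin}
Let $T$ be a normal integral arithmetic scheme with function field $K$, let $D\subsetneq T$ be closed with complement $U$, and let $F$ be a local system. Let $\Pi=\operatorname{Gal}(K^s/K)$, let $T^+$ be the normalization of $T$ in $K^s$, and put $M=F(K^s)$. The \emph{fixed locus} of a subgroup $H\subset\Pi$ is the closed set of points of $T^+$ whose inertia group contains $H$.

\begin{lemma}\label{lem:irreducible}
The fixed locus of any $H\subset\Pi$ is irreducible or empty.
\end{lemma}

\begin{proof}
It suffices to show that two fixed points $x,y$ have a common generization which is fixed. Their images lie in an affine open subset $\Spec A\subset T$. The points $x$ and $y$ determine strict henselizations $A_x,A_y\subset K^s$ of $A$, on which $H$ acts trivially. Let $B\subset K^s$ be the image of $A_x\otimes_AA_y$. An \'etale cover of a closed subscheme is refined by the restriction of an \'etale cover of the ambient scheme. So by Theorem \ref{thm:tools}(2), every \'etale cover of $\Spec B$ has a section. As $B$ is a domain, it is local and strictly henselian.

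The integral closure $B^+$ of $B$ in $K^s$ is thus local, and its residue field is purely inseparable over that of $B$. Hence $H$ acts trivially on this residue field, and the image $z\in T^+$ of the closed point of $\Spec B^+$ is fixed. The ring $B^+$ contains the integral closures of $A_x$ and $A_y$ in $K^s$, which are $\OO_{T^+,x}$ and $\OO_{T^+,y}$. So $z$ is a generization of $x$ and $y$.
\end{proof}

Let $G$ run through the finite quotients of $\Pi$ through which the action on $M$ factors, and let $T_G$ be the corresponding normalization. Then $T=T_G/G$ and $M_T=F$. For an open subset or a localization $Y$ of $T$, let $\cF_G(Y)$ be the family of subgroups that fix a geometric point of $T_G$ above $Y$. We put
$$
\cF_G=\cF_G(T),\qquad\cE_G=\cF_G(U),\qquad\cA_G=\cA(\cF_G,\cE_G).
$$
A transition map $G'\to G$ sends inertia groups onto inertia groups. So the spaces $\cF_G$ form an inverse system, compatibly with the maps $\gamma_G\colon T\to\cF_G$, and the $\cA_G$ form a direct system on it. By \eqref{eq:u}, we have compatible morphisms $\gamma_G^{-1}\cA_G\to\cK_D$.

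\begin{proposition}\label{prop:inertia}
For all $i$ and $j$, the map
$$
\varinjlim_G H^i(\cF_G,\tau_{\leq j}\cA_G)\lra H^i(T,\tau_{\leq j}\cK_D)
$$
is an isomorphism.
\end{proposition}

\begin{proof}
By the hypercohomology spectral sequences, it suffices to prove the two claims below. We will use the following consequences of compactness. A compatible system of conjugacy classes of subgroups of the groups $G$ comes from a closed subgroup $H\subset\Pi$. If all images of $H$ fix a geometric point above a given point, or above a given open subset, of $T$, then so does $H$.

\smallskip\noindent\textbf{Step 1.} We have $\varinjlim_G\gamma_G^{-1}\cH^q(\cA_G)\simeq\cH^q(\cK_D)$.

Let $x\in T$, $T_x=\Spec\OO_{T,x}$ and $U_x=T_x\cap U$. The smallest open neighbourhood of $\gamma_G(x)$ is $\cF_G(T_x)$. So the stalk of $\cA_G$ at $\gamma_G(x)$ is the kernel of the surjection
$$
C(\cF_G(T_x))\lra C(\cF_G(T_x)\cap\cE_G).
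$$
Clearly $\cF_G(U_x)\subset\cF_G(T_x)\cap\cE_G$. Conversely, $\cF_{G'}(T_x)\cap\cE_{G'}$ maps into $\cF_G(U_x)$ for $G'$ large. Otherwise, compactness would give a subgroup $H\subset\Pi$ with a fixed point above $x$ and one above $U$, but none above $U_x$. This is impossible: by Lemma \ref{lem:irreducible} the fixed locus has a generic point, which lies above $U_x$. By the five lemma, it now suffices to show that
$$
\varinjlim_G H^q(C(\cF_G(Y)))\simeq H^q(Y,F)\qquad\text{for }Y=T_x\text{ and }Y=U_x.
$$

Call a finite $\Pi$-set admissible if the inertia group of each point above $Y$ has a fixed point on it. The sets $\Omega_{\cF_G(Y)}$ are admissible, and for large $G$ they map to any given admissible set. Two maps between the same $\Pi$-sets induce homotopic maps of \v Cech complexes. So the left-hand side is the colimit of $H^q(\Map_\Pi(\Omega^{\bullet+1},M))$ over all admissible $\Omega$, ordered by the existence of a map.

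If $Y_1\to Y$ is an \'etale cover with $Y_1$ affine, then $\Omega=Y_1(K^s)$ is admissible. The fibre powers of $Y_1$ are normal, so the sections of $F$ on them agree with the sections on their generic fibres. Hence the \v Cech complex of $Y_1\to Y$ is $\Map_\Pi(\Omega^{\bullet+1},M)$. Conversely, for admissible $\Omega$ the sheaf $\Omega_Y$ has non-empty stalks. It thus has a section over some \'etale cover $Y_1$. This gives a map $Y_1(K^s)\to\Omega$, compatible with the maps to $H^q(Y,F)$. The colimit is therefore the \v Cech cohomology of $Y$, and Theorem \ref{thm:tools}(2) concludes Step 1.

\smallskip\noindent\textbf{Step 2.} For every abelian sheaf $\mathcal B$ on $\cF_G$, we have $\varinjlim_{G'}H^p(\cF_{G'},\mathcal B)\simeq H^p(T,\gamma_G^{-1}\mathcal B)$.

By the Godement resolution on the finite space $\cF_G$, we may assume that $\mathcal B$ is the constant sheaf on a closed subset, with value $B$, say. Consider the spectral space $\cF_\infty=\varprojlim\cF_{G'}$ and the map $\gamma\colon T\to\cF_\infty$. Cohomology commutes with cofiltered limits of spectral spaces. So it suffices to show that
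$$
\Phi(C):=\operatorname{Cone}\big(R\Gamma(C,B)\to R\Gamma(\gamma^{-1}(C),B)\big)
$$
is acyclic for every closed $C\subset\cF_\infty$.

If $C$ is irreducible, it is the closure of the point given by a closed subgroup $H\subset\Pi$. By compactness, the fixed locus of $H$ is non-empty and $\gamma^{-1}(C)$ is its image in $T$. By Lemma \ref{lem:irreducible}, this image is irreducible. Constant sheaves on irreducible spaces are flasque, so $\Phi(C)$ is acyclic.

Suppose that some $\Phi(C)$ is not acyclic. Among all closed $C$, choose a non-zero class $\eta\in H^p(\Phi(C))$ with $p$ minimal. The functor $H^p\Phi$ turns filtered intersections into colimits. By Zorn's lemma, we may thus assume that $\eta$ vanishes on all proper closed subsets of $C$. Since $C$ is neither empty nor irreducible, it is a union of proper closed subsets $C_1$ and $C_2$. By Mayer--Vietoris, $\eta$ comes from $H^{p-1}(\Phi(C_1\cap C_2))=0$, a contradiction.
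\end{proof}

\subsection{Extension to a smooth projective family}

\begin{proposition}\label{prop:extension}
Let $\pi\colon T\to X$ be an $\ell'$-alteration of regular arithmetic schemes, $D\subsetneq T$ closed, $F$ a local system on $X$, and $c\geq1$. Assume that $a\in H^i_D(T,F)$ comes from $H^i(T,\tau_{\leq i-c+1}\cK_D)$. Then there are $p\colon V\to X$, $R\subset Y\subset V$ and $\beta$ as in Definition \ref{def:presentation}(1) and (2), an $\ell'$-alteration $\rho\colon T'\to T$ with $T'$ regular, and an $X$-morphism $g\colon T'\to V\setminus R$, such that
$$
g^{-1}(Y)\subset\rho^{-1}(D)\qquad\text{and}\qquad g^\ast\beta=\rho^\ast a\ \text{ in }H^i_{\rho^{-1}(D)}(T',F).
$$
\end{proposition}

\begin{proof}
Let $X'\to X$ be a connected finite \'etale Galois cover that trivializes $F$, and embed its function field into $K^s$ over that of $X$. By Proposition \ref{prop:inertia}, there are $G$ and $\xi\in H^i(\cF,\tau_{\leq i-c+1}\cA)$ such that $\xi_T$ maps to $a$; we drop the index $G$ from $\cF$, $\cE$ and $\cA$. Enlarging $G$, we may assume that it acts on $X'$ and that we have an equivariant map $T_G\to X'$. For every $\tilde Q$ with an equivariant map to $X'$, the sheaf $M_Q$ is the pullback of $F$.

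\smallskip\noindent\textbf{Step 1.} Construction of $V$.

Choose a closed immersion $T_G\to\PP^m_X$. Its translates under $G$ give an equivariant closed immersion
$$
T_G\lra P:=X'\times(\PP^m)^G,
$$
where $G$ acts on $X'$ and permutes the other factors. The action on $P$ is generically free, because it is so on $T_G$. Let $G_1\subset G$ be an $\ell$-Sylow subgroup, and apply Theorem \ref{thm:gabber} to its action on $P$. We get morphisms
\begin{equation}\label{eq:chain}
T\longleftarrow T_G/G_1\lra P/G_1\longleftarrow Q:=P'/G_1\longleftarrow V.
\end{equation}
Let $V^\circ\subset V$ be the preimage of $Q_{\cF}$, let $\gamma\colon V^\circ\to\cF$ be the induced map, and put $D_V=\gamma^{-1}(\cF\setminus\cE)$. Let $\xi_V\in H^i_{D_V}(V^\circ,F)$ be the pullback of $\xi_Q$. The closed set $V_{\geq s}=\bigcup_{s'\geq s}V_{s'}$ has codimension at least $s$ in each fibre over $X$.

\smallskip\noindent\textbf{Step 2.} The class $\xi_V$ vanishes on $V^\circ\setminus V_{\geq c}$.

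Send $v\in V^\circ\cap V_s$ with $s<c$ to the pair $(s,\gamma(v))$, and let $\Sigma$ be the finite set of values. We give $\Sigma$ the topology in which $(s',H')$ is a proper specialization of $(s,H)$ if and only if $s'>s$ and $H'$ contains a conjugate of $H$. By Theorem \ref{thm:gabber}(2), the map $V^\circ\setminus V_{\geq c}\to\Sigma$ preserves specializations. Its fibres are constructible, so it is continuous. The projection $\Sigma\to\cF$ is continuous as well.

By \eqref{eq:u}, the restriction of $\xi_V$ is therefore the image of a class in $H^i(\Sigma,\tau_{\leq i-c+1}\cA)$. The trivial group lies in $\cE$, so the pullback of $\cA$ to $\Sigma$ is supported on the closed subspace where $1\leq s\leq c-1$. This subspace has dimension at most $c-2$, and it is empty if $c=1$. Since $(c-2)+(i-c+1)<i$, the group in question is zero.

\smallskip\noindent\textbf{Step 3.} Construction of $Y$, $R$ and $\beta$.

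Let $Y$ be the closure of $D_V\cap V_{\geq c}$ in $V$, and put $R=Y\setminus V^\circ$. By Step 2 and excision, $\xi_V$ comes from a class $\beta\in H^i_Y(V^\circ,F)=H^i_Y(V\setminus R,F)$. We have $Y\subset V_{\geq c}$. A point of $Y\cap V_c$ is a specialization of a point of $D_V\cap V_c$. It has the same stabilizer, and so it lies in $V^\circ$. Hence $R\subset V_{\geq c+1}$, as required.

\smallskip\noindent\textbf{Step 4.} Construction of $T'$.

The generic point of $T_G/G_1$ maps to a point $y$ in the image of the free locus of $P$, where $P/G_1$ is regular. A regular system of parameters defines a valuation with centre $y$ and with the same residue field as $y$. Since $V\to P/G_1$ is proper and birational, the fibre over $y$ thus has a rational point. We get a rational map $T_G/G_1\dashrightarrow V$ over $P/G_1$. Let $T'$ be a regular $\ell'$-alteration of the closure of its graph, with the induced maps $\rho\colon T'\to T$ and $g\colon T'\to V$. The degree of $\rho$ is prime to $\ell$, because $[G:G_1]$ is.

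The immersion $T_G\to P$ preserves stabilizers, and the stabilizer of a point of $P'$ is contained in that of its image in $P$. Hence $g(T')\subset V^\circ$ and $g^{-1}(D_V)\subset\rho^{-1}(D)$. Applying \eqref{eq:natural} to the first three arrows in \eqref{eq:chain}, we find that $g^\ast\xi_V=\rho^\ast a$ with support in $\rho^{-1}(D)$. This proves the proposition.
\end{proof}

\section{The moving lemma}\label{sec:moving}

\subsection{Arithmetic schemes}

\begin{theorem}\label{thm:arithmetic}
Let $X$ be a regular integral arithmetic scheme, $F$ a local system, and $Z\subset X$ closed of codimension at least $c\geq1$. Then every $\alpha\in H^i_Z(X,F)$ has a $c$-presentation. Moreover, $X$ is effaceable.
\end{theorem}

\begin{proof}
The first assertion, for all open subsets of $X$, implies the second. Indeed, an element of $\cH^i(N^c\cK_X)_x$ is represented by a class with support of codimension at least $c$ on a neighbourhood $U$ of $x$. Apply Proposition \ref{prop:presentation} on $U$, with $\cS$ consisting of $U$ and the closure of $x$. Then $x\notin Z'$ and $\codim W\geq c-1$, so the element dies in $\cH^i(N^{c-1}\cK_X)_x$.

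We prove the first assertion by induction on $\dim X$. The case $Z=\emptyset$ is trivial. Let $\pi\colon T\to X$ be as in Theorem \ref{thm:tools}(1), and put $D=\pi^{-1}(Z)$. By Lemma \ref{lem:pullback}, $\pi^\ast\alpha\in N^cH^i_D(T,F)$. The intersections $D_J$ are regular arithmetic schemes of smaller dimension than $X$, hence effaceable by induction. So Lemma \ref{lem:leray} shows that Proposition \ref{prop:extension} applies to $a=\pi^\ast\alpha$.

As $T'$ is projective over $X$, we may replace $V$ by $V\times\PP^m$ with $m\geq1$, pull back $R$, $Y$ and $\beta$, and assume that $g$ is a closed immersion. Its codimension is the relative dimension $n$ of $p$. Put $\theta=\cl(T')$. Then $(T',\theta)$ is a regular class with $T'\cap R=\emptyset$ and $p(T'\cap Y)\subset Z$. With support in $T'\cap p^{-1}(Z)$, both $\theta\cup\beta$ and $\theta\cup p^\ast\alpha$ equal the Gysin image of $\rho^\ast\pi^\ast\alpha$. By the projection formula,
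$$
p_\ast(\theta\cup\beta)=p_\ast\theta\cup\alpha=\deg(T'/X)\cdot\alpha\quad\text{in }H^i_Z(X,F),
$$
where $p_\ast\theta\in H^0(X,\Lambda)$ is computed at the generic point. It remains to divide $\beta$ by the degree, which is a unit in $\Lambda$.
\end{proof}

\subsection{Regular models}
For a general regular scheme, we first descend a class near one point to a regular arithmetic scheme, without losing codimension.

\begin{lemma}\label{lem:limit}
Let $A$ be a regular local ring. Write $A=\varinjlim A_\lambda$ as in Theorem \ref{thm:tools}(3), where after localizing we may assume that all maps are local.
\begin{enumerate}
\item $\Spec A$ is effaceable.
\item Let $Z\subset\Spec A$ be closed of codimension at least $c$, and let $\alpha\in H^i_Z(A,F)$. For large $\lambda$, there is a closed subset of $\Spec A_\lambda$ of codimension at least $c$ whose preimage lies in $Z$, and a class with this support that maps to $\alpha$.
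\end{enumerate}
\end{lemma}

\begin{proof}
The local system $F$ descends to $A_\lambda$ for large $\lambda$. \'Etale cohomology commutes with the limit, and so does the Zariski cohomology of the sheaves $\cH^q$ and of the truncations of $\cK$. The same holds with supports.

(1) We use induction on $\dim A$, the case of fields being trivial. Let $t$ be a regular parameter of $A$. It comes from a regular parameter of $A_\lambda$ for large $\lambda$. By induction, $A/t$ and $A[1/t]$ are effaceable. By Theorem \ref{thm:arithmetic}, so are $A_\lambda$, $A_\lambda/t$ and $A_\lambda[1/t]$. Write $C^\bullet_q$ for the global sections of the Cousin complex. Purity gives an exact sequence
$$
0\lra C^{\bullet-1}_{q-1}(A/t,F(-1))\lra C^\bullet_q(A,F)\lra C^\bullet_q(A[1/t],F)\lra0,
$$
and likewise for $A_\lambda$. The latter shows that $H^p(A_\lambda[1/t],\cH^q)=0$ for $p>0$. In the limit, we find that $C^\bullet_q(A[1/t],F)$ is exact in positive degrees. Hence $C^\bullet_q(A,F)$ is exact in degrees at least $2$. Its cohomology in degree $1$ is a quotient of the cokernel of the residue map $H^q(A[1/t],F)\to H^{q-1}(A/t,F(-1))$. This map is onto, because $H^{q+1}_{\{t=0\}}(A,F)\to H^{q+1}(A,F)$ is a colimit of zero maps.

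(2) By (1), $H^p_Z(A,\cH^q)=0$ for $p<c$. So $\alpha$ comes from $H^i_Z(A,\tau_{\leq i-c}\cK)$. It thus comes from a class $\alpha_\lambda\in H^i_{Z_\lambda}(A_\lambda,\tau_{\leq i-c}\cK)$, where $Z_\lambda$ is a closed subset with preimage $Z$. Let $Z_0$ run through the closed subsets of $Z_\lambda$ that have codimension at least $c$ in $\Spec A_\lambda$. The Cousin resolution shows that
$$
\varinjlim_{Z_0}H^p_{Z_\lambda}(\Spec A_\lambda\setminus Z_0,\cH^q)=0\qquad\text{for }p\geq c.
$$
Hence $\alpha_\lambda$ vanishes off some $Z_0$, and so it comes from a class with support in $Z_0$.
\end{proof}

Next we turn such a local model into a global one. It is essential that only points of $Z$ are discarded.

\begin{proposition}\label{prop:model}
Let $X$ be a regular integral scheme with an ample line bundle $L$. Let $Z\subset X$ be closed of codimension at least $c\geq1$, let $\alpha\in H^i_Z(X,F)$, and let $b\in Z$. Then $\alpha$ has a $c$-presentation over some open subset of $X$ that contains $b$ and $X\setminus Z$.
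\end{proposition}

\begin{proof}
By Theorem \ref{thm:arithmetic} and base change, it suffices to find such an open subset $X^b$, a morphism $\iota\colon X^b\to X_1$ to a regular arithmetic scheme from which $F$ is pulled back, a closed subset $Z_1\subset X_1$ of codimension at least $c$ with $\iota^{-1}(Z_1)\subset Z$, and a class $\alpha_1\in H^i_{Z_1}(X_1,F)$ that maps to $\alpha|_{X^b}$.

\smallskip\noindent\textbf{Step 1.} A model for $F$ and a local model for $\alpha$.

Let $X'\to X$ be a finite \'etale Galois cover with group $\Delta$ that trivializes $F$. The translates of an embedding $X'\subset\PP^m_X$ give an equivariant map from $X'$ to the free locus of $(\PP^m_{\Z[1/\ell]})^\Delta$. The quotient $B$ of this locus is a smooth arithmetic scheme, and $F$ is pulled back along $X\to B$.

Apply Lemma \ref{lem:limit}(2) to $\OO_{X,b}$ and spread out. We get an affine neighbourhood $U=\{s\neq0\}$ of $b$, with $s\in H^0(X,L^a)$, and a $B$-morphism $\varphi\colon U\to X_0$ to a regular affine arithmetic scheme. We also get a closed subset $Z_0\subset X_0$ of codimension at least $c$ with $\varphi^{-1}(Z_0)\subset Z$, and a class $\alpha_0\in H^i_{Z_0}(X_0,F)$ that maps to $\alpha|_U$.

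\smallskip\noindent\textbf{Step 2.} A smooth ambient scheme.

Replacing $s$ by a power, we find sections $\tau_1,\dots,\tau_k\in H^0(X,L^a)$ with common zero set $Z$. Let $z_1,z_2,\dots$ be finitely many generators of the ideal of $Z_0$. After raising $s$ and the $\tau_\mu$ to a common power, we can write $\tau_\mu/s=\sum_jg_{\mu j}\varphi^\ast z_j$ with $g_{\mu j}\in\OO(U)$. Replace $X_0$ and $Z_0$ by their products with an affine space, and $\varphi$ by $(\varphi,(g_{\mu j}))$. Then there are functions $t_\mu$ on $X_0$ that vanish on $Z_0$ and satisfy $\varphi^\ast t_\mu=\tau_\mu/s$.

Let $y_1,\dots,y_d$ generate $\OO(X_0)$. For large $N$, the sections $s^N\varphi^\ast y_j$ extend to sections of $L^{aN}$ on $X$. Together with $(s:\tau_1:\dots:\tau_k)$, they define a morphism
$$
\psi\colon U\cup(X\setminus Z)\lra P:=B\times\Tot\big(\OO_{\PP^k}(N)^{\oplus d}\big),
$$
where $\Tot$ now denotes the total space. Let $x_0,\dots,x_k$ be the coordinates of $\PP^k$. On $U$, the map $\psi$ is the composition of $\varphi$ with the closed immersion of $X_0$ into the chart $\{x_0\neq0\}=B\times\A^k\times\A^d$ given by the $t_\mu$ and the $y_j$. The closed subset $O=\{x_1=\dots=x_k=0\}$ of $P$ contains $Z_0$, and $\psi^{-1}(O)=Z\cap U$.

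\smallskip\noindent\textbf{Step 3.} The global model.

The closure of $X_0$ in $P$ may be singular, so we perturb its equations away from $O$. Choose a line bundle $\mathcal M$ on $P$, sections $f_1,\dots,f_r$ of $\mathcal M$ that vanish on $X_0$, and an open neighbourhood $P'$ of $\varphi(b)$ on which they cut out $X_0\cap P'$, of pure codimension $r$. Let $E$ be the total space of $\mathcal M(-2)^{\oplus rk}$ over $P''=P'\cup(P\setminus O)$, with fibre coordinates $u_{j\mu}$. Define $X_1\subset E$ by
$$
f_j=\sum_{\mu=1}^ku_{j\mu}x_\mu^2\qquad(j=1,\dots,r).
$$
Over $P\setminus O$, this is a bundle of affine spaces. At a point over $O\cap P'$, the equations are congruent to the $f_j$ modulo the square of the maximal ideal, and the $f_j$ are part of a regular system of parameters. So $X_1$ is regular of pure codimension $r$ in $E$.

Let $Z_1\subset E$ be the preimage of the closed subset $Z_0\cap P'$ of $P''$. It lies in $X_1$ and has codimension at least $c$ there. Let $\alpha_1$ be the image of $\alpha_0$ under
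$$
H^i_{Z_0}(X_0\cap P',F)\simeq H^{i+2r}_{Z_0}(P'',F(r))\lra H^{i+2r}_{Z_1}(E,F(r))\simeq H^i_{Z_1}(X_1,F).
$$
The zero section of $E$ over $P'$ meets $X_1$ in $X_0\cap P'$, which is regular of codimension $r$. Hence $\alpha_1$ restricts to $\alpha_0$ on $X_0\cap P'$.

Put $X^b=\psi^{-1}(P'')$; it contains $b$ and $X\setminus Z$. The sections $\psi^\ast f_j$ vanish on the dense open subset $U$, hence everywhere. So $\psi$ and the zero section give a morphism $\iota\colon X^b\to X_1$, and $\iota^{-1}(Z_1)\subset Z$. The classes $\iota^\ast\alpha_1$ and $\alpha$ agree on the neighbourhood $\varphi^{-1}(P')$ of $Z\cap X^b$. By excision, they agree in $H^i_Z(X^b,F)$.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{thm:body}
Let $X$ be a regular integral scheme with an ample line bundle, $F$ a local system, and $Z\subset X$ closed of codimension at least $c\geq1$. Then every $\alpha\in H^i_Z(X,F)$ is $c$-movable.
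\end{theorem}

\begin{proof}
Fix $\cS$; we may assume $X\in\cS$. Consider triples $(Z_1,W_1,B)$ of closed subsets with $Z\cup Z_1\subset W_1$, $B\subset Z\cap Z_1$ and
$$
\codim_{\cS}(Z_1\setminus B)\geq c,\qquad\codim_{\cS}(W_1\setminus Z)\geq c-1,
$$
such that $\alpha$ agrees in $H^i_{W_1}(X,F)$ with some $\alpha_1\in H^i_{Z_1}(X,F)$. One such triple is $(Z,Z,Z)$. As $X$ is Noetherian, we can choose one with $B$ minimal. We have to show that $B=\emptyset$.

Suppose that $b\in B$. The set $Z_1$ has codimension at least $c$ in $X$. By Propositions \ref{prop:model} and \ref{prop:presentation}, there is a closed subset $B_1\subset Z_1$ with $b\notin B_1$ such that $\alpha_1$ is $c$-movable on $X\setminus B_1$. Let $Z'\subset W\subset X\setminus B_1$ be the resulting subsets, relative to the restriction of $\cS$. Then $Z_2=Z'\cup B_1$ and $W_2=W\cup W_1$ are closed in $X$, and $\alpha$ dies in $H^i_{W_2}(X\setminus Z_2,F)$. Moreover,
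$$
Z_2\setminus(B\cap B_1)\subset Z'\cup(Z_1\setminus B),\qquad W_2\setminus Z\subset(W\setminus Z_1)\cup(W_1\setminus Z).
$$
So $(Z_2,W_2,B\cap B_1)$ is again a triple as above. This contradicts the minimality of $B$.
\end{proof}

\section{Proofs of the results in the introduction}

\subsection{The moving lemma and its corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Conditions (1) and (2) are stable under finite unions. So we may assume that $X$ is integral, that $F$ is $\ell$-primary, and that there is only one class. By generic flatness and Noetherian induction, $X$ is a finite disjoint union of integral locally closed subschemes $X_a$ over which $f$ is flat. If $s\in S$ maps to $X_a$, then
$$
\dim\OO_{S,s}\geq\dim\OO_{f^{-1}(X_a),s}\geq\codim_{\bar X_a}(f(s)).
$$
Now apply Theorem \ref{thm:body} with $\cS$ consisting of $X$ and the closures $\bar X_a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:uniform}]
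Let $N$ be the order of $F$. By Deligne's finiteness theorem \cite[Th.\ finitude]{De}, the higher direct images of $F$ from $X$ and from $X\setminus Z$ to $\Z[1/N]$, respectively $\Z_p[1/N]$, are constructible. Constructible sheaves of $\Z/N$-modules on these bases have finite cohomology groups; see \cite[Chapter II]{Mi2}. So $H^i_Z(X,F)$ is finite, and we apply Theorem \ref{thm:main} to all its elements.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:effacement}]
Represent the class on an open neighbourhood $U$ of $S$, and apply Theorem \ref{thm:main} to $S\subset U$. Since $\dim S<c$, the set $Z'$ misses $S$. Take for $W$ the union of $Z$ with the closure in $X$ of the subset provided by the theorem. It follows that $H^\ast_Z(X_S,F)\to H^\ast(X_S,F)$ is zero, which gives the exact sequences.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:purity}]
We argue as in \cite[Section 6.4]{Sch}. For (1), let a class be defined on a member $U$ of $F^S_jX$, and assume that it vanishes on $F_jX$. It comes from $H^\ast_Z(U,F)$ with $\codim Z\geq j+1$. By Theorem \ref{thm:main}, it also comes from $H^\ast_{Z'}(U,F)$, where $\codim Z'\geq j+1$ and $Z'\cap S=\emptyset$. So it vanishes on the member $U\setminus Z'$ of $F^S_jX$.

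For (2), let $a\in H^i(X\setminus Z,F)$ with $\codim Z\geq j+2$. Apply Theorem \ref{thm:main} with $c=j+2$ to the residue $\partial a\in H^{i+1}_Z(X,F)$. Then $Z'\cap S=\emptyset$, and $\partial a$ dies in $H^{i+1}_W(X\setminus Z',F)$. Hence the restriction of $a$ to the member $X\setminus W$ of $F_jX$ extends to the member $X\setminus Z'$ of $F^S_{j+1}X$.
\end{proof}

\subsection{The counterexample}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We eliminate the primes of height at least $2$, in the spirit of Claborn \cite{Cl}. For a regular domain $B$ and an ideal $J=(f_1,\dots,f_k)$ whose zero set has codimension at least $2$, put
$$
B\langle J\rangle=B[w_1,\dots,w_k]\big/\big(\textstyle\sum f_jw_j-1\big).
$$
Its spectrum is a bundle of affine spaces over the complement of the zero set of $J$. Starting with $A_0=\Z_{(p)}$, define
$$
A_{m+1}=A_m[y_m]\langle p,y_m\rangle\langle J_m\rangle,\qquad A=\varinjlim A_m.
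$$
All these rings are countable. So we can choose the ideals $J_m$ such that every prime of height at least $2$ of every $A_j$ generates the unit ideal of $A$.

The maps $A_m\to A_{m+1}$ are smooth. Their fibres are geometrically integral or empty, and they are non-empty over primes of height at most $1$. Hence a height one prime of $A_m$ generates a non-zero prime in each later $A_j$. If $\mathfrak q\subset A$ is a non-zero prime, then $\mathfrak q\cap A_j$ has height one for all large $j$. It follows that $\mathfrak q$ is generated by $\mathfrak q\cap A_m$ for some $m$ and has height one. So $A$ is Noetherian by Cohen's theorem, and it is a Dedekind domain. Let $z$ be the prime $pA$.

The element $y_m$ is a unit in $A_{m+1}/p$. Its Kummer class gives a class $\alpha_m\in H^3_z(X,\Z/\ell^\nu(2))$ for every $\nu$. Let $U$ be an open neighbourhood of $z$. It contains $\Spec A[1/g]$ for some $g\notin pA$. Choose $m$ with $g\in A_m$, and put
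$$
Y=\Spec A_m[1/g,y_m]\setminus\{p=y_m=0\}.
$$
The classes $\alpha_0,\dots,\alpha_m$ are defined on $Y$. Consider their images in $H^3(Y,\Z/\ell^\nu(2))$, and the residues of these along $\{p=y_m=0\}$. By purity, the residues lie in $H^0(A_m[1/g]/p,\Z/\ell^\nu)=\Z/\ell^\nu$. The residue of $\alpha_m$ is $\pm1$. For $j<m$, the class $\alpha_j$ is pulled back from $A_m$, and so its residue is zero.

The scheme $\Spec A[1/g]$ is obtained from $Y$ by repeatedly passing to bundles of affine spaces and removing closed subsets of codimension at least $2$. By homotopy invariance and purity, both operations are injective on $H^3$. Hence $\sum_{j\leq m}a_j\alpha_j$ has non-zero image in $H^3(U,\Z/\ell^\nu(2))$ whenever $a_m\neq0$ in $\Z/\ell^\nu$. The case $\nu=1$ proves (1). For (2), lift the element $\sum_{j\geq0}\ell^j\alpha_j$ of $\varprojlim_\nu H^3_z(X,\Z/\ell^\nu(2))$ to continuous cohomology. Its image on $U$ is non-zero modulo $\ell^{m+1}$.
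\end{proof}

\end{document}
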